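\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=2.3cm,a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title[Decay of the critical bridge partition function]{Decay of the critical bridge partition function of self-avoiding walk on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_T$ be the critical partition function of self-avoiding bridges of height $T$ on $\Z^d$, $d\ge2$. We prove that $B_T$ tends to $0$, and that its average over the heights up to $T$ is at most $C/(\log T)^c$. In particular, Kesten's irreducible bridge has infinite expected height. This was known on the hexagonal lattice, where the proofs use the parafermionic observable, but to our knowledge not on $\Z^2$, $\Z^3$ or $\Z^4$. It strengthens the theorem of Duminil-Copin and Hammond that the expected length is infinite, and it improves exponentially on the rate recently obtained for that theorem by Arik\"ok, Panagiotis, Pischke and Powell. The proof rests on a cut-and-paste map that turns vertical bridges into horizontal ones.
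\end{abstract}

\maketitle

\section{Introduction}

A walk on a graph is \emph{self-avoiding} if no vertex appears in it twice. Such walks were proposed as a model of linear polymers \cite{Flory}, and \cite{Lectures,MS} are standard accounts of the subject. This article is about \emph{bridges}, the self-avoiding walks that cross a slab of $\Z^d$ from one face to the other. We prove that their total weight at the critical fugacity tends to zero as the slab becomes thicker. The corresponding theorem on the hexagonal lattice depends on an exact identity special to that lattice. Our proof uses only the symmetries of $\Z^d$, and works in every dimension $d\ge2$.

\subsection{Background: Bridges at criticality}

Let $c_n$ be the number of $n$-step self-avoiding walks from the origin, and let $\mu_c=\lim c_n^{1/n}$ be the connective constant. Write $x$ and $y$ for the first two coordinates. A self-avoiding walk $(\gamma_0,\dots,\gamma_n)$ from the origin is a bridge if $0<y(\gamma_i)\le y(\gamma_n)$ for all $i\ge1$, and $y(\gamma_n)$ is then its \emph{height}. Let $b_n$ be the number of $n$-step bridges, and set
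\[
B_T=\sum_{\gamma\text{ bridge of height }T}\mu_c^{-|\gamma|},
\]
where $|\gamma|$ is the length.

Hammersley and Welsh \cite{HW} showed that $b_n^{1/n}\to\mu_c$. Kesten \cite{Kesten} proved that the weights $\mu_c^{-|\gamma|}$ define a probability measure $\PP$ on \emph{irreducible} bridges, those which are not a concatenation of two shorter ones. Thus $b_n\mu_c^{-n}$ and $B_T$ are renewal sequences. They are bounded by $1$, and they tend to $0$ exactly when the length, respectively the height, of an irreducible bridge has infinite mean.

Duminil-Copin and Hammond \cite{DCH} proved that the length has infinite mean, and deduced that the walk is sub-ballistic. Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP} made their argument quantitative. The key estimate in \cite{APPP} is
\begin{equation}\label{eq:APPP}
\frac1T\sum_{n=1}^Tb_n\mu_c^{-n}\le\frac{C}{\log\log T}.
\end{equation}

The statement about heights is stronger, since an irreducible bridge may be long and wide without being tall. On the hexagonal lattice, $B_T\to0$ was proved by Beaton, Bousquet-M\'elou, de Gier, Duminil-Copin and Guttmann \cite{BBDDG}. Glazman and Manolescu \cite{GM} obtained a logarithmic rate, Krachun and Panagiotis \cite{KP} obtained a polynomial one, and the order $T^{-1/4}$ is announced in \cite{OAI}. These results build on the parafermionic observable of \cite{DCS}, which is not available for the uniform model on $\Z^d$. In dimensions $2$, $3$ and $4$ we know of no earlier proof that $B_T\to0$.

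\subsection{Main results}

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line.

\begin{theorem}[Main result]\label{thm:main}
Let $d\ge2$. Then $B_T\to0$ as $T\to\infty$. Moreover, for every $T\ge2$,
\[
\frac1T\sum_{t=1}^TB_t\le\frac{C}{(\log T)^c}.
\]
\end{theorem}

The height of a bridge is at most its length, so we obtain the following improvement of \eqref{eq:APPP}.

\begin{corollary}
For every $d\ge2$ and $T\ge2$, we have $\frac1T\sum_{n=1}^Tb_n\mu_c^{-n}\le C/(\log T)^c$.
\end{corollary}

We derive Theorem~\ref{thm:main} from a bound on the height $h$ of an irreducible bridge.

\begin{theorem}\label{thm:height}
For every $d\ge2$ and $T\ge2$, we have $\EE[h\wedge T]\ge c(\log T)^c$. In particular, $\EE[h]=\infty$.
\end{theorem}

The true decay of $B_T$ is expected to be polynomial, and we do not prove this. Remark~\ref{rem:loss} identifies the step that limits us to a power of the logarithm.

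\subsection{Overview of the proof}

The stickbreak argument of \cite{DCH} needs a long bridge to stay in a vertical cone. This follows from finite expected length, but it is not an evident consequence of finite expected height. In \cite{BBDDG} the missing control on the width comes from the observable. We take a different route, which allows the irreducible bridges to be wide.

Cut a vertical bridge at its rightmost point, and glue its two original ends together. After a reflection, the result is a \emph{horizontal} bridge, to which Kesten's relation applies again. The two ends of this horizontal bridge used to be adjacent and to avoid each other. We call a pair of disjoint bridges with adjacent starting points a \emph{hairpin}. The weight of vertical bridges is thus bounded in terms of the weight of horizontal hairpins.

The main observation is that the same operation can be applied to hairpins. Since the two axes are equivalent, this bounds the weight of hairpins in terms of itself. If tall irreducible bridges are rare, the bound is a contraction, and the total weight of hairpins is small. It is then too small to account for the vertical bridges, which contribute a constant at each scale.

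Reflecting part of a walk at an extremal point goes back to \cite{HW}, and exploiting the equivalence of the axes is the idea behind the stickbreak of \cite{DCH}. Lu \cite{Lu} studied the two branches at an extremal point as independent Kesten bridges, in order to improve the Hammersley--Welsh bound on $\Z^2$. Lemma~\ref{lem:trans}(b) is a variant of the classical argument of Sparre Andersen.

Section~\ref{sec:structure} defines the map, states three inequalities and deduces the theorems from them. The inequalities are proved in Sections~\ref{sec:bridges}--\ref{sec:rotated}.

\section{Preliminaries}

\subsection{Notation and definition of the model}

A \emph{path} is a finite nonempty sequence of distinct vertices in which consecutive vertices are adjacent. Paths are counted up to translation. From now on $|\gamma|$ is the number of \emph{vertices} of $\gamma$. The \emph{weight} of $\gamma$ is $\mu_c^{-|\gamma|}$, and the weight of a set of paths is the sum of their weights. We write $e_x,e_y$ for the first two unit vectors, and we think of $y$ as vertical.

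Let $\ext_x(\gamma)$ be the number of values taken by $x$ on $\gamma$. An \emph{$x$-cut} of $\gamma$ is an edge parallel to $e_x$ whose bisecting hyperplane is crossed by no other edge of $\gamma$. An \emph{$x$-bridge} is a path on which $x$ is minimal at the first vertex and maximal at the last. Its height is $h(\gamma)=\ext_x(\gamma)$. We also allow an empty bridge, of weight $1$ and height $0$. The same definitions apply to $y$, and ``bridge'' alone means $y$-bridge. Deleting the first vertex identifies the bridges of the introduction with these, preserving weight and height.

\subsection{Bridges and renewal theory}

Bridges are concatenated by inserting a step $e_y$ between them. Deleting its $y$-cuts splits a bridge uniquely into irreducible bridges, which we call its \emph{pieces}. Kesten's relation (\cite{Kesten}; see also \cite[Section 4.2]{MS}) says that the irreducible bridges have total weight $1$. Their law $\PP$ is invariant under reflection in $x$. It is also invariant under \emph{reversal}, by which we mean reading a bridge backwards and reflecting it in $y$.

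Let $\omega^j$ be the concatenation of $j$ independent pieces, started at the origin. Let $S_j$ be its height and $X_j$ the $x$-coordinate of its endpoint. Then $B_t=\sum_{j\ge0}\PP(S_j=t)$. For $t\ge1$ and integers $a\ge0$, define
\[
L(t)=\EE[h\wedge t],\qquad k(t)=\frac t{L(t)},\qquad \rho(t)=\frac{\EE[(h\wedge t)^2]}{tL(t)}\le1,
\]
\[
k_a=k(2^a),\qquad\rho_a=\rho(2^a),\qquad R_a=\sum_{j=0}^a\rho_j,\qquad R_{-1}=0.
\]
The number $k(t)$ is the typical number of pieces needed to reach height $t$, and $\rho(t)$ measures the contribution of pieces of height comparable to $t$. The function $k$ is nondecreasing, $k(1)=1$, and $k(st)\le sk(t)$ for $s\ge1$.

\begin{lemma}\label{lem:renewal}
Let $t\ge1$ be an integer, $\theta\in(0,1]$ and $K\ge1$.
\begin{enumerate}
\item[(a)] $\sum_{s=0}^{t-1}B_s\le2k(t)$. Hence the expected number of $j$ for which $S_j$ lies in a given set of $t$ consecutive integers is at most $2k(t)$.
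\item[(b)] $k(t)\PP(h\ge\theta t)\le\rho(t)/\theta^2$, $\ \rho(t)\ge1/k(t)$, and $L(2t)\le(1+\rho(t))L(t)$.
\item[(c)] With $k=k(t)$, $\ \PP\big(\max_{j\le Kk}|S_j-jt/k|>\theta t\big)\le2K\rho(t)/\theta^2$.
\item[(d)] $\log L(2^n)\le R_n\le4+4\log L(2^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The sum is the expectation of the first $j$ with $S_j\ge t$. Up to that index the heights truncated at $t$ add up to at most $2t$, so Wald's identity gives the bound. The second claim follows by stopping at the first entrance to the set.

(b) The first two bounds are the inequalities of Markov and Jensen. The third follows from $L(2t)-L(t)\le t\PP(h\ge t)$.

(c) With probability at least $1-K\rho(t)$, none of the pieces is taller than $t$. Apply Kolmogorov's inequality to the truncated heights, which have mean $t/k$ and variance at most $\rho(t)t^2/k$.

(d) The lower bound follows from (b). Put $\Delta_0=1$ and $\Delta_j=L(2^j)-L(2^{j-1})$. Then $\EE[(h\wedge2^a)^2]\le2\sum_{j\le a}2^j\Delta_j$, so that $\rho_a\le2\sum_{j\le a}2^{j-a}\Delta_j/L(2^j)$. Summing over $a\le n$ gives $R_n\le4\sum_{j\le n}\Delta_j/L(2^j)\le4+4\log L(2^n)$.
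\end{proof}

\subsection{Horizontal fluctuations}

The sequence $(X_j)$ is a non-degenerate symmetric random walk. We use two classical facts.
\begin{itemize}
\item The Kolmogorov--Rogozin inequality \cite{Petrov} gives $\PP(|X_j|\le w)\le Cw/\sqrt j$ for $w\ge1$.
\item L\'evy's inequalities \cite[Proposition 2.3]{LT} concern a sum $Z$ of independent symmetric variables. The probability that some summand has modulus at least $r$ is at most $2\PP(|Z|\ge r)$, and the same bound holds for the probability that some partial sum does.
\end{itemize}

\begin{lemma}\label{lem:trans}
All parameters below are positive integers, except that $D$ may be $0$.
\begin{enumerate}
\item[(a)] $\PP(\ext_x(\omega^j)\le w)\le2e^{-cj/w^2}$.
\item[(b)] Let $p\ge q$. The probability that pieces $p+1,\dots,p+q$ reach a strictly larger value of $x$ than pieces $1,\dots,p$ is at most $2\sqrt{q/p}$.
\item[(c)] If $\ell\,\PP(|X_1|\ge r)\ge1$ and $j\ge\ell$, then $\PP(x<r\text{ on }\omega^j)\le16\sqrt{\ell/j}$.
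\item[(d)] $\PP(x\le D\text{ on }\omega^q,\ X_q\le0)\ge\frac12\PP(x\le D\text{ on }\omega^q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A block of $\lceil Cw^2\rceil$ pieces has horizontal displacement larger than $w$ with probability at least $1/2$, and disjoint blocks are independent.

(b) Let $K=\lfloor p/q\rfloor$, and consider $K+1$ consecutive blocks of $q$ pieces. Let $\pi$ be the probability that the last block goes strictly further right than all the others. By reversal, the first block does so with the same probability. For $1\le i\le K$, let $E_i$ be the event that block $i$ goes strictly further right than all earlier blocks, and block $i+1$ goes strictly further right than all later ones. By independence, $\PP(E_i)\ge\pi^2$. On $E_i$, the overall maximum can be attained only in blocks $i$ and $i+1$, so at most two of these events occur. Therefore $\pi\le\sqrt{2/K}\le2\sqrt{q/p}$.

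(c) L\'evy's inequality gives $\PP(X_\ell\le-r)\ge(1-e^{-1})/4\ge1/8$. Suppose that a block of $\ell$ pieces with displacement at most $-r$ is followed by $j$ pieces that move less than $r$ to the right of their starting point. Then the block goes strictly further right than those $j$ pieces. By (b) and reversal, this has probability at most $2\sqrt{\ell/j}$.

(d) If $x\le D$ on $\omega^q$ and $X_q>0$, then the reversed bridge, translated to the origin, satisfies $x\le D$ and has negative displacement.
\end{proof}

\section{The structure of the proof}\label{sec:structure}

\subsection{The rotation map}

Let $\gamma=(\gamma_1,\dots,\gamma_n)$ be a path, and let $x_{\min},x_{\max}$ be the extreme values of $x$ on it. After reflecting $\gamma$ in $x$ if necessary, we have
\begin{equation}\label{eq:side}
x(\gamma_1)+x(\gamma_n)\le x_{\min}+x_{\max}.
\end{equation}
In this position, an edge $f$ of $\gamma$ is called a \emph{hinge} if the following two conditions hold.
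\begin{itemize}
\item Both endpoints of $f$ have $x=x_{\max}$.
\item Deleting $f$ leaves paths $\gamma^-\ni\gamma_1$ and $\gamma^+\ni\gamma_n$ such that $\gamma_1$ is a highest or a lowest vertex of $\gamma^-$, and $\gamma_n$ is a highest or a lowest vertex of $\gamma^+$.
\end{itemize}
Given a hinge, we proceed as follows. Reflect $\gamma^-$ in $y$ if $\gamma_1$ is not a lowest vertex of it. Reflect $\gamma^+$ in $y$ if $\gamma_n$ is not a highest vertex of it. In every case, reflect $\gamma^+$ in $x$. Let $\Gamma$ follow the new $\gamma^+$, then one step $e_y$, then the new $\gamma^-$. Call the inserted edge $g$. We call $(\Gamma,g)$ the \emph{rotation} of $(\gamma,f)$.

\begin{lemma}\label{lem:rot}
\begin{enumerate}
\item[(a)] $\Gamma$ is an $x$-bridge with the same weight as $\gamma$, and $g$ is a $y$-cut of $\Gamma$. Moreover, $\ext_x(\gamma)\le\ext_x(\Gamma)<2\ext_x(\gamma)$ and $\ext_y(\Gamma)=\ext_y(\gamma^-)+\ext_y(\gamma^+)$.
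\item[(b)] Each pair $(\Gamma,g)$ is the rotation of at most $16d$ pairs $(\gamma,f)$.
\item[(c)] Write the $x$-bridge $\Gamma$ as a concatenation $\Gamma_1J\Gamma_2$, where $J$ is the piece containing $g$. If $\gamma$ has no $x$-cut, then $|h(\Gamma_1)-h(\Gamma_2)|<h(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two parts of $\Gamma$ lie on opposite sides of the hyperplane bisecting $g$. So $\Gamma$ is self-avoiding and $g$ is a $y$-cut. Place $g$ at $x=0$. The first part starts at $x(\gamma_n)-x_{\max}$ and stays in $[x(\gamma_n)-x_{\max},\,x(\gamma_n)-x_{\min}]$. The second part ends at $x_{\max}-x(\gamma_1)$ and stays in $[x_{\min}-x(\gamma_1),\,x_{\max}-x(\gamma_1)]$. By \eqref{eq:side}, $\Gamma$ is therefore an $x$-bridge. Its height is $2x_{\max}-x(\gamma_1)-x(\gamma_n)+1$, which satisfies the stated bounds.

(b) To recover $(\gamma,f)$ it suffices to know the direction of $f$ and which of the three optional reflections were made.

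(c) The image of $\gamma^+$ is contained in $\Gamma_1J$, so $\ext_x(\gamma^+)\le h(\Gamma_1)+h(J)$. Suppose that $h(\Gamma_2)\ge h(\Gamma_1)+h(J)$. The edge joining $J$ to $\Gamma_2$ comes from an $x$-cut of $\gamma^-$ whose hyperplane is at distance $h(\Gamma_2)-\frac12$ from $x_{\max}$. The path $\gamma^+$ does not reach that hyperplane, so this edge is an $x$-cut of $\gamma$, a contradiction. The other inequality is proved in the same way.
\end{proof}

For integers $a,b\ge0$, consider the paths $\gamma$ that have no $x$-cut and satisfy $\ext_y(\gamma)\le2^a$ and $\ext_x(\gamma)\le2^b$. Let $G(a,b)$ be the weight of the set of all $\Gamma$ obtained by rotating such a path at a hinge. Each $\Gamma$ is counted once, however many edges $g$ it arises with.

\subsection{Hairpins}

Let $e$ be a unit lattice vector orthogonal to $e_y$, and let $\alpha$ and $\beta$ be bridges started at $0$ and at $e$. Follow $\alpha$ backwards, visit $-e_y$ and $e-e_y$, and then follow $\beta$. If $\alpha$ and $\beta$ are disjoint, the result is a path, which we call a \emph{hairpin} with \emph{legs} $\alpha,\beta$. A hairpin has exactly one edge at its lowest level, so it determines $\alpha$, $\beta$ and $e$.

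Now choose $e$ uniformly, and build the two legs from independent infinite sequences of pieces with law $\PP$. A given hairpin $\gamma$ is formed by initial segments of these sequences with probability at most $\mu_c^{2-|\gamma|}$. Stop each leg at the end of the first piece that brings its height to at least $t$. Let $F(t,w)$ be the event that the stopped legs form a hairpin with $\ext_x\le w$. This event is decreasing in $t$. Define
\[
m(a,b)=k_a\,\PP\big(F(2^a,2^b)\big),\qquad M(a,b)=1+\sum_{j=0}^am(j,b),\qquad M(-1,b)=1.
\]
Since $m(0,b)\le1$ and $m(a+1,b)\le2m(a,b)$, we have
\begin{equation}\label{eq:triv}
M(a+1,b)\le3M(a,b)\qquad(a\ge-1).
\end{equation}

\subsection{Three inequalities}

The first inequality says that rotated paths are plentiful.

\begin{proposition}\label{prop:bridges}
For all $n\ge0$, we have $n\le C\big(1+R_n+G(n,n)\big)$.
\end{proposition}

The second is obtained by rotating hairpins.

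\begin{proposition}\label{prop:hairpins}
For all $a,b\ge0$,
\[
M(a,b)\le C\Big(1+a\wedge b+G(a,b)+\sum_{j=0}^a\rho_jM(j-1,b)\Big).
\]
\end{proposition}

The third bounds rotated paths by hairpins, with the two axes exchanged.

\begin{proposition}\label{prop:rotated}
For every $\varepsilon>0$ there is $C_\varepsilon=C_\varepsilon(d)$ such that, for all $a,b\ge0$,
\[
G(a,b)\le\varepsilon M(b,a)+C_\varepsilon\sum_{j=0}^b\rho_jM(j-1,a).
\]
\end{proposition}

\subsection{Deducing the main results}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Fix $n$. For $\lambda\ge1$, let
\[
\Phi=\max\big\{e^{-\lambda(R_a+R_b)}M(a,b):\ -1\le a\le n,\ 0\le b\le n\big\},
\]
which is finite by \eqref{eq:triv}. Let $0\le a,b\le n$. Since $\lambda\rho_je^{\lambda R_{j-1}}\le e^{\lambda R_j}-e^{\lambda R_{j-1}}$, we have
\[
\sum_{j=0}^a\rho_jM(j-1,b)\le\frac\Phi\lambda\,e^{\lambda(R_a+R_b)}.
\]
Using this with $a$ and $b$ exchanged, Proposition~\ref{prop:rotated} gives
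\begin{equation}\label{eq:G}
G(a,b)\le\kappa\,\Phi\,e^{\lambda(R_a+R_b)},\qquad\text{where }\kappa=\varepsilon+C_\varepsilon/\lambda .
\end{equation}
Apply Proposition~\ref{prop:bridges} and \eqref{eq:G} at the index $s=a\wedge b$. This yields
\[
e^{-\lambda(R_a+R_b)}s\le Ce^{-2\lambda R_s}\big(1+R_s+G(s,s)\big)\le C(2+\kappa\Phi).
\]
Inserting these three bounds into Proposition~\ref{prop:hairpins}, we find that
\[
\Phi\le C_0\big(1+\kappa\Phi+\Phi/\lambda\big),
\]
where $C_0$ depends only on $d$. Choose first $\varepsilon$ and then $\lambda$ so that $C_0(\kappa+1/\lambda)\le1/2$. Then $\Phi\le2C_0$, uniformly in $n$. By Proposition~\ref{prop:bridges}, \eqref{eq:G} and Lemma~\ref{lem:renewal}(d),
\[
n\le Ce^{2\lambda R_n}\le C\,L(2^n)^{8\lambda}.
\]
The theorem follows because $L$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:renewal}(a) gives $\sum_{t=1}^TB_t\le2k(T+1)\le4T/L(T)$, so the averaged bound follows from Theorem~\ref{thm:height}. Since $\PP(h=1)>0$ and $\EE[h]=\infty$, the renewal theorem gives $B_T\to0$.
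\end{proof}

\begin{remark}\label{rem:loss}
The terms $\rho_jM(j-1,\cdot)$ come from hairpins in which one leg makes a tall jump early. There we discard the requirement that the jump avoid the other leg. As a result we control $M$ only by a power of $L$, and this is why the final rate is logarithmic.
\end{remark}

\section{Rotating bridges: proof of Proposition~\ref{prop:bridges}}\label{sec:bridges}

We may assume that $n$ is large and that $R_n\le n/200$, as otherwise there is nothing to prove. Put $T=2^n$. By Lemma~\ref{lem:renewal}(d), $L(T)\le T^{1/100}$.

For a bridge satisfying \eqref{eq:side}, every edge in the level $x=x_{\max}$ is a hinge. Suppose that there is no such edge. Then only endpoints of the bridge lie in that level. By \eqref{eq:side}, if one endpoint is at $x_{\max}$ then the other is at $x_{\min}$. Therefore:
\begin{equation}\label{eq:hinge}
\parbox{0.85\textwidth}{A bridge with at least two vertices and no hinge is an $x$-bridge when read in one of its two directions, and it has an $x$-cut.}
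\end{equation}
The $x$-cut in question is the edge leading to the endpoint at $x_{\max}$.

We first show that the pieces cannot be too wide.

\begin{lemma}\label{lem:width}
For $j\le T^{1/50}$, both $\ext_x(\omega^j)$ and $\ext_y(\omega^j)$ are at most $T$ with probability at least $1-CT^{-1/50}$.
\end{lemma}

\begin{proof}
Let $t=\lceil T^{1/20}\rceil$. Then $\PP(h>t)\le L(t)/t\le T^{-1/25}$. Consider next the pieces with $h\le t$ and $\ext_x\ge\sqrt T$. Rotate each of them at a hinge, or use \eqref{eq:hinge} if there is none. This produces $x$-bridges of height at least $\sqrt T$ with $\ext_y\le2t$. Each of these arises at most $Ct$ times, because it has at most $2t$ $y$-cuts.

Sort these $x$-bridges by their number $i$ of pieces, and exchange the axes. By Markov's inequality and Lemma~\ref{lem:trans}(a), their weight is at most
\[
\sum_{i\le t^3}\PP(S_i\ge\sqrt T)+\sum_{i>t^3}2e^{-ci/t^2}\le\frac{t^6L(T)}{\sqrt T}+Ct^2e^{-ct}.
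\]
Multiplied by $Ct$, this is at most $CT^{-1/25}$. A union bound over the $j$ pieces completes the proof.
\end{proof}

\begin{lemma}\label{lem:nocut}
Let $p_j$ be the probability that $\omega^j$ has no $x$-cut and that both of its extents are at most $T$. Then $\sum_{j\ge3}p_j/j\ge cn$.
\end{lemma}

\begin{proof}
Let $Q(i)$ be the least integer $r\ge0$ with $\PP(|X_i|>r)\le1/20$. There is a constant $i_0$ such that $Q(i)\ge1$ for $i\ge i_0$.

Let $i\ge i_0$ and $i\le i'<2i$. By L\'evy's inequality, $\PP(|X_{i'}|\ge Q(i))\ge1/40$. Also, $X_{32i}$ is a sum of $16$ independent copies of $X_{i'}$ and an independent symmetric remainder. So $u=\PP(|X_{i'}|>Q(32i))$ satisfies $1-(1-u)^{16}\le1/10$, whence $u\le1/80$. Thus
\begin{equation}\label{eq:quant}
\PP\big(Q(i)\le|X_{i'}|\le Q(32i)\big)\ge1/80 .
\end{equation}
In particular, $Q(32i)\ge Q(i)$.

There are at least $cn$ values $i=i_0\,32^s$ with $32i\le T^{1/50}$. For these, $Q(32i)\le T$ by Lemma~\ref{lem:width}. Hence at least half of them satisfy $Q(32i)\le CQ(i)$. For such an $i$ and each $i'\in[i,2i)$, \eqref{eq:quant} provides an $r\ge1$ with $\PP(r\le|X_{i'}|\le2r)\ge c$.

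It follows that, with probability at least $c$, three consecutive blocks of $i'$ pieces have horizontal displacements $v_1,-v_2,v_3$, where $0<v_1,v_3\le v_2\le v_1+v_3$. In that case each of the three blocks crosses every hyperplane $\{x=\text{const}\}$ that separates the two endpoints of $\omega^{3i'}$. Every other such hyperplane is crossed an even number of times. So $\omega^{3i'}$ has no $x$-cut, and $p_{3i'}\ge c$ by Lemma~\ref{lem:width}. Summing over $i'$ and $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bridges}]
Let $\gamma$ be a bridge counted by $p_j$. By \eqref{eq:hinge} it has a hinge $f$. Let $(\Gamma,g)$ be the rotation of $(\gamma,f)$, and note that no reflection in $y$ is made.

Concatenate infinitely many copies of $\gamma$ in both directions. The resulting periodic path has exactly $j$ $y$-cuts per period. Its $y$-increments are those of $\Gamma$ followed by that of $f$, repeated periodically, and $g$ corresponds to one of the $y$-cuts. So $\Gamma$ and the $y$-increment of $f$ determine $j$, and they leave at most $j$ possibilities for $g$. By Lemma~\ref{lem:rot}(b), $\sum_{j\ge3}p_j/j\le CG(n,n)$. Now apply Lemma~\ref{lem:nocut}.
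\end{proof}

\section{Rotating hairpins: proof of Proposition~\ref{prop:hairpins}}

Hairpins without an $x$-cut will be rotated. Those with an $x$-cut will be unfolded into bridges, using the following lemma.

\begin{lemma}\label{lem:unfold}
Let $t\ge1$ be an integer. Consider the hairpins such that
\begin{itemize}
\item both legs have height in $[7t,8t]$;
\item each leg has an initial sequence of pieces with total height in $[3t,4t]$;
\item the hairpin has an $x$-cut at a level $y<2t$.
\end{itemize}
Their total weight is at most $36k(t)$.
\end{lemma}

\begin{proof}
Take the first $x$-cut along the hairpin whose vertical distance from the first vertex is at least $5t$. One exists by the third condition, and its level $y_0$ lies in $[-1,3t)$. By the second condition, each of the two sides of this cut has its highest level at the corresponding endpoint of the hairpin.

Reflect the first side in the hyperplane $y=y_0$. The result is self-avoiding, because the two sides are separated in $x$. The reflected side starts at its lowest level, which is below $-1$, and it stays below level $6t$. So the result is a bridge, and its height is at most $16t+1$.

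The reflection changes neither the $x$-cuts nor the vertical distances along the first side. The chosen cut can therefore be recognised in the image, and the map is injective. By Lemma~\ref{lem:renewal}(a), the weight of the image is at most $2k(18t)\le36k(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hairpins}]
We will choose a constant $\theta\in(0,1/100]$, and then a constant $\eta\in(0,\theta/10]$. Fix $b$ and put $w=2^b$. For $s\ge0$ we estimate $m(s+2,b)$, writing $t=2^s$ and $k=k_s$.

If $\rho_s>\eta$, then \eqref{eq:triv} gives
\begin{equation}\label{eq:bad}
m(s+2,b)\le4m(s,b)\le(12/\eta)\,\rho_sM(s-1,b).
\end{equation}
In Steps 1--4 we assume that $\rho_s\le\eta$. By Lemma~\ref{lem:renewal}(b), we then have $\theta t\ge\theta k\ge10$.

\medskip\noindent\textbf{Step 1: Overshoots.}
Let $F'$ be the event that $F(t,w)$ occurs and both stopped legs have height at most $(1+\theta)t$. On $F(t,w)\setminus F'$, one leg has some height $v<t$ and then receives a piece taller than $\theta t$. If $v\in[2^j,2^{j+1})$, then $F(2^j,w)$ has occurred without using that piece. Given $F(2^j,w)$, the leg has on average at most $2k_j$ renewal heights in that interval. Including the case $v=0$, we obtain
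\begin{equation}\label{eq:over}
k\,\PP\big(F(t,w)\setminus F'\big)\le4k\,\PP(h>\theta t)\,M(s-1,b)\le4\theta^{-2}\rho_sM(s-1,b).
\end{equation}

\medskip\noindent\textbf{Step 2: A likely event.}
From now on, the pieces of each leg are numbered starting after the stopped leg. Let $U_{i,j}$ be the vertex sequence formed by the stopped legs extended by $i$ and $j$ pieces. Put
\[
p=\lfloor(1-20\theta)k\rfloor,\quad p'=\lfloor(1-10\theta)k\rfloor,\quad k'=\lfloor k\rfloor,\quad q=k'-p'\ge9\theta k,
\]
and let $I=[k,(1+\theta)k]\cap\Z$. Let $D\ge0$ be the least integer with $\PP(x\le D\text{ on }\omega^q)\ge\theta$. Let $\mathcal R$ be the event that both legs have the following properties.
\begin{enumerate}
\item[(R1)] For $j\le2k$, the total height of pieces $1,\dots,j$ is within $\theta t$ of $jt/k$.
\item[(R2)] Pieces $p+1,\dots,\max I$ stay within the range of $x$-values of pieces $1,\dots,p$.
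\item[(R3)] The bridge formed by pieces $p'+1,\dots,k'$ moves at least $D$ to the right of its starting point, and also at least $D$ to the left of it.
\end{enumerate}
This event is independent of the stopped legs. By Lemma~\ref{lem:renewal}(c), Lemma~\ref{lem:trans}(b) and the minimality of $D$,
\[
\PP(\mathcal R^c)\le8\eta/\theta^2+C\sqrt\theta+4\theta .
\]
We choose $\theta$ and $\eta$ so that this is at most $1/8$. Let $E=F(4t,w)\cap F'\cap\mathcal R$. Since $k_{s+2}\le4k$, \eqref{eq:over} gives
\begin{equation}\label{eq:good}
m(s+2,b)\le\tfrac12m(s,b)+C\rho_sM(s-1,b)+4k\,\PP(E).
\end{equation}

On $E$, the height of either leg
\begin{equation}\label{eq:heights}
\begin{aligned}
&\text{after $p$ pieces is at most }(2-18\theta)t,\\
&\text{after $p'$ pieces lies in }[(2-12\theta)t,\,2t],\\
&\text{after $i\in I$ pieces lies in }[(2-\theta)t,\,(2+3\theta)t].
\end{aligned}
\end{equation}
In particular, for $i,j\in I\cup\{k'\}$, the sequence $U_{i,j}$ is a hairpin with $\ext_x\le w$ and $\ext_y\le4t$. By (R2), its extreme $x$-values are attained in $U_{p,p}$.

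Moreover, every $x$-cut of $U_{i,j}$ is an edge of $U_{p,p}$. Indeed, after an $x$-cut in a later piece, the leg would visit $x$-values that it had not visited before, contradicting (R2).

Split $E$ into the event $E_1$ on which $U_{k',k'}$ has no $x$-cut, and the event $E_2$ on which it has one.

\medskip\noindent\textbf{Step 3: No $x$-cut.}
On $E_1$, none of the hairpins $U_{i,j}$ with $i,j\in I$ has an $x$-cut. Let $\mathcal H$ be the set of hairpins that occur in this way. As $|I|\ge\theta k/2$, the weight of $\mathcal H$ is at least $ck^2\PP(E_1)$.

Let $\gamma=U_{i,j}\in\mathcal H$, reflected so that \eqref{eq:side} holds. Some vertex of $U_{p,p}$ has $x=x_{\max}$. It is an interior vertex of $\gamma$, so one of its two edges lies in the level $x=x_{\max}$. Call this edge $f$. Each of $\gamma^-,\gamma^+$ consists of the pieces of one leg with index larger than $p$, together with some vertices of $U_{p,p}$. By \eqref{eq:heights}, each has a highest vertex at the endpoint of $\gamma$. So $f$ is a hinge. Let $(\Gamma,g)$ be the rotation of $(\gamma,f)$.

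We claim that at most $k$ edges $g$ occur with a given $\Gamma$. Let $y_1,y_2$ be the levels of the endpoints of $\Gamma$, and let $y(g)$ be the level of the midpoint of $g$. The heights of the two legs differ by at most $4\theta t$, so
\[
|2y(g)-y_1-y_2|\le4\theta t+1 .
\]
Any two possible edges $g$ are therefore within vertical distance $4\theta t+1$ of each other. Fix one of them. By \eqref{eq:heights}, the part of $\Gamma$ within vertical distance $17\theta t-1$ of it comes entirely from pieces with index larger than $p$. The $y$-cuts of $\Gamma$ in that range are $g$ itself and edges joining such pieces. There are at most $44\theta k+1\le k$ of them, which proves the claim.

Let $G_s$ be the weight of the set of paths $\Gamma$ obtained. By Lemma~\ref{lem:rot}(b), the weight of $\mathcal H$ is at most $CkG_s$. Hence
\begin{equation}\label{eq:E1}
k\,\PP(E_1)\le CG_s .
\end{equation}
Each of these paths has $t\le\ext_y(\Gamma)\le5t$, so it occurs for at most three values of $s$. Consequently,
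\begin{equation}\label{eq:sumG}
\sum_{s\le a-2}G_s\le3G(a,b),
\end{equation}
where we set $G_s=0$ if $\rho_s>\eta$.

\medskip\noindent\textbf{Step 4: An $x$-cut.}
Let $\mathcal S$ be the event that
\begin{itemize}
\item $U_{p',p'}$ is a hairpin, and the first two lines of \eqref{eq:heights} hold;
\item some edge of $U_{p,p}$ is an $x$-cut of $U_{p',p'}$, and its hyperplane $\Pi$ is at distance more than $D$ from both endpoints of $U_{p',p'}$.
\end{itemize}
On $E_2$, pieces $p'+1,\dots,k'$ do not cross the hyperplane of the cut. By (R3), this shows that $E_2\subset\mathcal S$. The event $\mathcal S$ does not depend on the pieces with index larger than $p'$.

Condition on the earlier pieces, and suppose that $\mathcal S$ occurs. By Lemma~\ref{lem:trans}(d), a block of $q$ pieces has probability at least $\theta/2$ of moving at most $D$ towards $\Pi$ and ending no closer to $\Pi$ than it started. Using $\lceil1/\theta\rceil$ blocks, a leg stays on its side of $\Pi$ for the next $\lfloor6k\rfloor$ pieces with probability at least $\zeta=(\theta/2)^{\lceil1/\theta\rceil}$.

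Decrease $\eta$ so that $12\eta/\theta^2\le\zeta/2$. By Lemma~\ref{lem:renewal}(c), the following then has conditional probability at least $\zeta^2/4$. Both legs stay on their sides of $\Pi$ for the next $\lfloor6k\rfloor$ pieces, and for each $j\le6k$ their next $j$ pieces have total height within $\theta t$ of $jt/k$.

On this event the legs remain disjoint. Indeed, the new pieces of either leg lie above $U_{p,p}$, and $\Pi$ separates them from the pieces of the other leg with index larger than $p$. The edge crossing $\Pi$ remains an $x$-cut. Hence, for all $i,j\in[5.2k,5.8k]$, the hairpin $U_{p'+i,p'+j}$ satisfies the conditions of Lemma~\ref{lem:unfold}. There are at least $k^2/4$ such pairs $(i,j)$, so $ck^2\PP(\mathcal S)\le36k$.

On $E_2$ we also know that pieces $1,\dots,k'$ of the first leg have $\ext_x\le w$. Together with Lemma~\ref{lem:trans}(a), this gives
\begin{equation}\label{eq:E2}
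k\,\PP(E_2)\le C\min\big\{1,\ ke^{-ck/w^2}\big\}.
\end{equation}

\medskip\noindent\textbf{Step 5: Summation.}
If $\rho_s\le\eta$, then $k_{s+1}\ge\frac32k_s$ by Lemma~\ref{lem:renewal}(b). So at most $C(1+b)$ such scales have $k_s\le w^3$. At the others, the right-hand side of \eqref{eq:E2} is at most $Ck_s\exp(-ck_s^{1/3})$, and these terms have a bounded sum. Thus \eqref{eq:E2} contributes at most $C(1+a\wedge b)$ in total over $s\le a-2$.

Now sum \eqref{eq:bad} and \eqref{eq:good} over $s\le a-2$. Using \eqref{eq:E1}, \eqref{eq:sumG} and $m(0,b)+m(1,b)\le3$, we obtain
\[
M(a,b)\le\tfrac12M(a,b)+C\Big(1+a\wedge b+G(a,b)+\sum_{s=0}^a\rho_sM(s-1,b)\Big).
\]
Since $M(a,b)$ is finite, this completes the proof.
\end{proof}

\section{Counting rotated paths: proof of Proposition~\ref{prop:rotated}}\label{sec:rotated}

For each $\Gamma$ counted by $G(a,b)$, choose one pair $(\gamma,f)$ that produces it, and write $\Gamma=\Gamma_1J\Gamma_2$ as in Lemma~\ref{lem:rot}(c). At the cost of a constant factor, we may fix the direction of $f$, the reflections that were made, and which of $\Gamma_1,\Gamma_2$ has the smaller height. Put $h=h(J)$, and let $r$ be the vertical distance between the endpoints of $J$. We record three constraints.
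\begin{enumerate}
\item[(i)] Inside $\gamma$, the paths corresponding to $\Gamma_1$ and $\Gamma_2$ are disjoint and leave from the two endpoints of $f$ in the same horizontal direction. After a lattice symmetry taking that direction to $e_y$ and the $y$-axis to the $x$-axis, they are the legs of a hairpin. This hairpin has $\ext_x\le2^a$, and its legs have height at most $2^b$.
\item[(ii)] The heights of the two legs differ by less than $h$, and $h<2^{b+1}$.
\item[(iii)] We have $r\ge1$. Each leg, read from the end at which it is attached to $J$, moves less than $r$ in one prescribed transverse direction.
\end{enumerate}
Constraint (ii) is contained in Lemma~\ref{lem:rot}. Constraint (iii) holds because $g$ is a $y$-cut lying in $J$, with $\Gamma_1$ below it and $\Gamma_2$ above it.

After exchanging the axes, the sum over $J$ is an expectation under $\PP$. For a given $J$, define
\[
\ell=\ell(J)=\big\lceil1/\PP(|X_1|\ge r)\big\rceil .
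\]

\medskip\noindent\textbf{The sum over the legs.}
Fix $J$. If the shorter leg is empty, then (ii) and Lemma~\ref{lem:renewal}(a) show that the legs have total weight at most $2k(h)$.

Suppose instead that the shorter leg has height in $[2^s,2^{s+1})$, where $0\le s\le b$. By (i), the legs stopped at height $2^s$ realise $F(2^s,2^a)$. These stopped legs have total weight at most $C\,\PP(F(2^s,2^a))$.

The remaining pieces of the shorter leg form a bridge of height less than $2^s$. Such bridges have weight at most $2k_s$. If $\ell\le k_s$, we can do better by using (iii). Let $j_0=\lceil k_s^{2/3}\ell^{1/3}\rceil\ge\ell$. The bridges with fewer than $j_0$ pieces have weight at most $j_0$. For the others, reverse the bridge. Apply Lemma~\ref{lem:trans}(c) to its first $j_0$ pieces and Lemma~\ref{lem:renewal}(a) to the rest. Their weight is at most $32k_s\sqrt{\ell/j_0}$. In all cases, the remainder of the shorter leg has weight at most
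\[
Ck_s\min\big\{1,(\ell/k_s)^{1/3}\big\}.
\]
Given the shorter leg, the remainder of the longer leg has weight at most $2k(h)$, by (ii). Altogether,
\begin{equation}\label{eq:Gsum}
G(a,b)\le C\,\EE\big[k(h);\,h<2^{b+1}\big]+C\sum_{s=0}^bm(s,a)\,\Theta_s,
\end{equation}
where
\[
\Theta_s=\EE\Big[k(h)\min\big\{1,(\ell/k_s)^{1/3}\big\};\ h<2^{b+1}\Big].
\]

\medskip\noindent\textbf{The sum over $J$.}
By Lemma~\ref{lem:renewal}(b),
\begin{equation}\label{eq:dyadic}
\EE\big[k(h);\ 2^j\le h<2^{j+1}\big]\le2\rho_j .
\end{equation}
For every $t$ we have $k(t)\le1/\PP(h\ge t)$, and hence $\PP(k(h)\ge u)\le1/u$. In the same way, $\PP(\ell\ge u)\le2/u$. So $\Lambda=\max\{k(h),\ell\}$ satisfies $\PP(\Lambda\ge u)\le3/u$.

Let $\delta\in(0,1)$, and let $K$ be an integer with $K\log2\ge1+\log(1/\delta)$. We split $\Theta_s$ into three parts.

First suppose that $k(h)\le\delta k_s$. Summing over dyadic ranges of $\Lambda$, this part is at most
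\[
C\sum_{u\in\{1,2,4,\dots\}}\frac{\min\{u,\delta k_s\}}{u}\Big(\frac u{k_s}\Big)^{1/3}\le C\delta^{1/3}.
\]

Next suppose that $h\ge2^{s-K}$. By \eqref{eq:dyadic}, this part is at most $2\sum_{j=(s-K)\vee0}^b\rho_j$.

Finally suppose that $h<2^{s-K}$ and $k(h)>\delta k_s$. This part is at most $k_s\PP(k(h)>\delta k_s)\le1/\delta$, and it vanishes unless $s>K$ and $k_{s-K}>\delta k_s$. By Lemma~\ref{lem:renewal}(b),
\[
k_s\ge2^K\exp\Big(-\sum_{j=s-K}^{s-1}\rho_j\Big)\,k_{s-K}.
\]
So this part vanishes unless $\sum_{j=s-K}^{s-1}\rho_j\ge1$.

Combining the three parts,
\[
\Theta_s\le C\delta^{1/3}+(2+1/\delta)\sum_{j=(s-K)\vee0}^b\rho_j .
\]
Insert this into \eqref{eq:Gsum}, bound the first term there by \eqref{eq:dyadic}, and exchange the sums over $s$ and $j$. We obtain
\[
G(a,b)\le C\delta^{1/3}M(b,a)+\frac C\delta\sum_{j=0}^b\rho_jM(j+K,a).
\]
By \eqref{eq:triv}, $M(j+K,a)\le3^{K+1}M(j-1,a)$. Choosing $\delta$ so that $C\delta^{1/3}\le\varepsilon$ proves Proposition~\ref{prop:rotated}. \qed

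\end{document}
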